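# Two-sample inference in high dimensions when only the difference is sparse

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two populations can be similar without either being simple. We study inference on the differences between their regression vectors and between their precision matrices, when only these differences are sparse and the dimension $p$ may far exceed the sample size $n$. If $s$ entries differ, at most $d$ of them in any row or column, the minimax rate for one entry is

$$\frac1{\sqrt n}+\frac{d\log p}{n}+s\Big(\frac{\log p}{n}\Big)^{3/2}$$

in a range that contains the boundary of root-$n$ inference. The number of changes may therefore be almost linear in $n$, although the individual parameters cannot be estimated at the root-$n$ rate. A procedure named TIDES attains this rate and gives pointwise and simultaneous confidence intervals for sub-Gaussian populations, without a linear model. It is built on an iteration, STIR, that learns an approximate inverse of a dense *population* matrix. The same iteration removes the assumption of a sparse inverse Hessian from debiased inference in smooth estimating equations, including misspecified regressions.

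## 1 Introduction

Many high-dimensional studies compare two populations: treated and untreated patients, healthy and diseased tissue, a system before and after an intervention. It is often plausible that the intervention changes few parameters. It is much less plausible that each population is described by few parameters. Zhu and Bradic (2016) asked how to carry out two-sample inference without the second kind of sparsity. Their two examples are also ours.

(a) *Differential regressions.* A response depends on many features in each population, and the feature distributions differ. We want to test whether the slopes agree, wholly or in part, and to give intervals for those that changed.

(b) *Differential networks.* Each population has a dense precision matrix. We want to find the edges whose weights changed, and to give intervals for the changes.

Some structure is needed: when $p>n$, a coefficient of a single unrestricted model cannot in general be estimated at rate $n^{-1/2}$ (Bradic, Fan and Zhu, 2022; Lu, 2026). We ask whether sparsity of the differences alone is enough, and how much of it is required.

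### 1.1 This paper

For $k\in\{A,B\}$ we observe $2n$ independent copies of a centered vector $z_k=(x_k^\top,y_k)^\top\in\mathbb R^{p+1}$. The two samples are independent, and $p\ge n$ throughout. Put

$$\Sigma_k=\mathbb E x_kx_k^\top,\qquad \Omega_k=\Sigma_k^{-1},\qquad \mu_k=\mathbb E x_ky_k,\qquad \beta_k=\Omega_k\mu_k .$$

The parameter of interest is the $p\times(p+1)$ matrix

$$\Gamma=[\Delta,\ \delta],\qquad \Delta=\Omega_B-\Omega_A,\qquad \delta=\beta_A-\beta_B .$$

It has at most $s$ nonzero entries, and at most $d$ in each row and column. No sparsity is imposed on $\beta_k$, $\Sigma_k$ or $\Omega_k$. We prove the following.

(a) Every entry of $\Gamma$ has an asymptotically exact confidence interval of length $O(n^{-1/2})$ when $d=o(\sqrt n/\log p)$ and $s=o(n/\log^{3/2}p)$. Slightly stronger conditions give exact simultaneous tests, including tests of $\beta_A=\beta_B$.

(b) Both orders are sharp, already for Gaussian data. The cubic term in the rate is the price of leaving the individual models dense.

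(c) In smooth estimating equations with an $s$-sparse solution, $s=o(\sqrt n/\log p)$ suffices for root-$n$ inference. The inverse Hessian may be dense and the model may be misspecified.

### 1.2 Previous work

Debiasing originates with Zhang and Zhang (2014), van de Geer et al. (2014) and Javanmard and Montanari (2014). Its general versions assume that a row of the inverse Hessian is sparse or approximately sparse (Bühlmann and van de Geer, 2015; Ning and Liu, 2017; Neykov et al., 2018). Javanmard and Montanari avoid this assumption in correctly specified linear models, and Cai, Guo and Ma (2023) avoid it in correctly specified binary regressions. Both use the fact that the noise is centered given the design.

For two regressions, Xia, Cai and Cai (2018) require sparse slopes. Gao and Wang (2022) allow dense slopes if $p$ is below the total sample size. Cho, Kley and Li (2024) allow them under a common design covariance.

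Zhu and Bradic (2016) assume that $\Pi=(\Sigma_A+\Sigma_B)^{-1}(\Sigma_A-\Sigma_B)$ has sparse columns. They also need Gaussian designs or an independence condition, and their power results need $\beta_A+\beta_B$ to be sparse. Their assumption and ours are not nested. A single changed edge generically makes $\Pi$ dense, while proportional covariances make $\Pi$ diagonal. Their size guarantee covers arbitrary error distributions, which ours does not.

Sparse differences of dense networks were estimated directly by Zhao, Cai and Li (2014), Yuan et al. (2017) and Cai and Zhang (2021). The tests of Xia, Cai and Cai (2015) rely on sparse individual networks. The closest work on intervals is Kim, Liu and Kolar (2021). They allow dense networks, but require a sparse inverse Hessian and fewer than order $\sqrt n$ changes. To our knowledge, neither the rate above nor result (c) has appeared before.

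### 1.3 Challenges of inference on a sparse difference

Debiasing needs a vector $u$ for which $\Sigma u$ is close to a basis vector $e_j$. Usually one estimates $\Sigma^{-1}e_j$, which is not possible here.

For example, let $w\perp e_1$ be a unit vector whose other entries are $\pm(p-1)^{-1/2}$, and let

$$\Sigma=I+(e_1w^\top+we_1^\top)/2 .$$

Then $\Sigma^{-1}e_1=(4e_1-2w)/3$ has $p-1$ unknown signs and an $\ell_1$ norm of order $\sqrt p$. Yet the very different vector $u=e_1$ satisfies $\|\Sigma u-e_1\|_\infty=1/(2\sqrt{p-1})$. Good directions can be easy to find even when the inverse is not.

Javanmard and Montanari choose $u$ to make $\|\hat\Sigma u-e_j\|_\infty$ small and then condition on the design. In our problem the noise is itself a function of the design, so that argument is unavailable. Sample splitting restores independence, but it requires $\|\Sigma u-e_j\|_\infty$ to be small for the population matrix. The usual bound on $\|(\hat\Sigma-\Sigma)u\|_\infty$ loses a factor $\|u\|_1$. Section 2.2 avoids that loss.

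### 1.4 Notation and organization of the paper

Write $\lambda=\sqrt{\log p/n}$. For a matrix, $\|\cdot\|_\infty$ is the largest absolute entry, and $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$ are the operator and Frobenius norms. The sub-exponential and sub-Gaussian norms are $\|\cdot\|_{\psi_1}$ and $\|\cdot\|_{\psi_2}$. The maps

$${\rm soft}_\tau(x)={\rm sign}(x)(|x|-\tau)_+,\qquad {\rm hard}_\tau(x)=x\mathbf 1\{|x|>\tau\}$$

act entrywise. Constants $c,C>0$ depend only on the fixed constants in the assumptions and algorithms.

Section 2 describes the methods. Section 3 treats general estimating equations, and Section 4 contains the two-sample theory. Proofs are in the appendix.

## 2 Methodology

### 2.1 A moment condition for the difference

Define

$$S_k=\mathbb E x_kz_k^\top=[\Sigma_k,\ \mu_k],\qquad H=\begin{pmatrix}\Sigma_B&\mu_B\\0&1\end{pmatrix}.$$

We have $\Sigma_A\Delta\Sigma_B=\Sigma_A-\Sigma_B$ and $\Sigma_A(\Delta\mu_B+\delta)=\mu_A-\mu_B$. Together these read

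$$\Sigma_A\Gamma H=S_A-S_B. \tag{2.1}$$

The first identity underlies direct estimation of networks (Zhao, Cai and Li, 2014). The factors $\Sigma_A$ and $H$ come from different samples, and we will approximately invert each separately.

### 2.2 Soft-Thresholded Iteration on Residuals (STIR)

Let $J_1,\dots,J_m$ be independent copies of a random square matrix with mean $J$. Given a target $\xi$, we seek a bounded $\hat u$ with $J\hat u$ uniformly close to $\xi$.

**Algorithm 1 (STIR).** The inputs are $\xi$, a starting vector $u_0$ (zero by default), and constants $L\ge2$ and $K_0$.

1. Set $\eta=L^{-3}$, $T=\lceil2L^4\log m\rceil$ and $\tau_t=K_0(t+1)^2\sqrt{\log p/m}$.
2. For $t=0,\dots,T$, let $\hat J_t$ be the average over a fresh block of $\lfloor m/(2(t+1)^2)\rfloor$ matrices.
3. Compute $a_1={\rm soft}_{\tau_0\|u_0\|_2}(\xi-\hat J_0u_0)$ and
$$a_{t+1}={\rm soft}_{\tau_t\|a_t\|_2}(a_t-\eta\hat J_ta_t),\qquad t=1,\dots,T.$$
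4. Return $\hat u=u_0+\eta\sum_{t=1}^Ta_t$.

Without noise or thresholding, this is the Neumann series for $J^{-1}\xi$. Thresholding may discard most of a term in Euclidean norm, so $\hat u$ need not approach $J^{-1}\xi$. But what is discarded is small in every coordinate, and what remains contracts. The discarded parts therefore have geometrically summable $\ell_\infty$ norms.

Related devices are Richardson iteration with coarsening (Cohen, Dahmen and DeVore, 2002), Neumann series with fresh samples (Agarwal, Bullins and Hazan, 2017), and boosting towards approximate moment conditions (Hébert-Johnson et al., 2018).

### 2.3 Two-sample Inference on DiffErenceS (TIDES)

Let $M$ be the bound in Assumption 2 below, and let $K$ be a tuning constant.

**Algorithm 2 (TIDES).**

1. On the first half of each sample, run STIR with $L=4M^2$ and all basis vectors as targets. The matrices $x_{A,i}x_{A,i}^\top$ give $U=(u_1,\dots,u_p)$. The matrices $x_{B,i}z_{B,i}^\top$, with the row $e_{p+1}^\top$ appended, give $V=(v_1,\dots,v_{p+1})$.
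2. From the second halves, form the sample averages $\hat\Sigma_k,\hat S_k,\hat H$ and the map
$$Z(D)=D+U^\top(\hat S_A-\hat S_B-\hat\Sigma_AD\hat H)V .$$
3. Set $D_0=0$. For $t=0,\dots,\lceil\log_2n\rceil$, compute
$$D_{t+1}={\rm hard}_{h_t}(Z(D_t)),\qquad h_t=K(2\lambda+2^{-t}).$$
4. Call the last iterate $\tilde\Gamma=[\tilde\Delta,\tilde\delta]$. Return $\hat\Gamma=Z(\tilde\Gamma)$.

Step 3 is iterative thresholding with decreasing thresholds, as in Maleki (2009). The algorithm uses only matrix products and thresholding, and it does not need $d$ or $s$.

For standard errors, put $\hat b_l=\tilde\Gamma\hat Hv_l$ and $\hat w_j=\tilde\Delta^\top\hat\Sigma_Au_j$. Indexing the second halves by $i\le n$, let

$$\hat f_{i,jl}=(u_j^\top x_{A,i})(v_l^\top z_{A,i}-\hat b_l^\top x_{A,i})-\big((u_j+\hat w_j)^\top x_{B,i}\big)(v_l^\top z_{B,i}). \tag{2.2}$$

Let $\hat\phi_{i,jl}$ be these values minus their average over $i$, and set $\hat\sigma_{jl}^2=n^{-1}\sum_i\hat\phi_{i,jl}^2$.

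For a fixed set $\mathcal G$ of entries, let $c_\alpha$ be the conditional $(1-\alpha)$-quantile of

$$\max_{(j,l)\in\mathcal G}\Big|n^{-1/2}\sum_i\epsilon_i\hat\phi_{i,jl}\Big|,$$

where the $\epsilon_i$ are independent standard normal multipliers. We reject $\Gamma_{\mathcal G}=0$ when $\sqrt n\max_{\mathcal G}|\hat\Gamma_{jl}|>c_\alpha$. Taking $\mathcal G$ to be the last column tests $\beta_A=\beta_B$. Taking part of that column tests partial equality of slopes, a problem posed by Zhu and Bradic (2016).

## 3 A debiasing principle without a sparse inverse

STIR applies beyond two-sample problems. Let $\theta_*\in\mathbb R^p$ solve $G(\theta_*)=0$, where $G(\theta)=\mathbb E g(\omega,\theta)\in\mathbb R^p$ and $g(\omega,\cdot)$ is continuously differentiable. In this section $s\ge1$ denotes the sparsity of $\theta_*$.

Take three independent blocks of observations, of sizes $m$, $m$ and $n$, with $m\le n$. The first gives a pilot estimator $\tilde\theta$. On the second, run STIR with the matrices $\nabla g(\omega_i,\tilde\theta)^\top$ and target $e_j$ to obtain $\hat u$. On the third, compute

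$$\hat\theta_j=\tilde\theta_j-\frac1n\sum_i\hat u^\top g(\omega_i,\tilde\theta),$$

and let $\hat\sigma^2$ be the sample variance of the summands.

**Assumption 1.** On the ball $\|\theta-\theta_*\|_2\le1/L$, and for all unit vectors $u,v$:

(i) $G$ has derivative $J(\theta)=\mathbb E\nabla g(\omega,\theta)$, with $v^\top J(\theta)v\ge1/L$, $\|J(\theta)\|_{\rm op}\le L$ and $\|J(\theta)-J(\theta')\|_{\rm op}\le L\|\theta-\theta'\|_2$.

(ii) $u^\top g(\omega,\theta)$ and $u^\top\nabla g(\omega,\theta)v$ have $\psi_1$ norm at most $L$, and ${\rm Var}(u^\top g(\omega,\theta))\ge1/L$.

In addition:

(iii) $\|\tilde\theta-\theta_*\|_1=O_P(s\sqrt{\log p/m})$ and $\|\tilde\theta-\theta_*\|_2^2=O_P(s\log p/m)$.

Condition (iii) is the usual Lasso guarantee (Negahban et al., 2012). Conditions (i) and (ii) cover least squares and logistic projections with well-conditioned sub-Gaussian data, bounded $\|\theta_*\|_2$ and nondegenerate scores. The projections need not be conditional means.

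**Theorem 1.** *Let Assumption 1 hold, let $K_0$ be sufficiently large, and suppose $s\log p/m=o(n^{-1/2})$. Then $\hat\sigma=O_P(1)$ and*

$$\sqrt n(\hat\theta_j-\theta_{*,j})/\hat\sigma\to\mathcal N(0,1)\quad\text{in distribution}.$$

*Put $u_*=J(\theta_*)^{-\top}e_j$. If STIR is started from a vector $u_0$ computed on the first block with $\|u_0-u_*\|_2=o_P(1)$, the same conclusion holds, and $\hat\sigma^2-{\rm Var}(u_*^\top g(\omega,\theta_*))=o_P(1)$.*

With $m=n$ the condition is $s=o(\sqrt n/\log p)$. This order cannot be improved, even in Gaussian linear models, when $s\le p^\gamma$ for some $\gamma<1/2$ (Cai and Guo, 2017). Under the same condition one may choose $m=o(n)$, so that splitting costs nothing asymptotically. The last assertion recovers the classical sandwich variance whenever $u_*$ is consistently estimable, at any rate.

## 4 Theoretical results

### 4.1 STIR properties

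**Theorem 2.** *Let $J$ have dimension at most $p+1$. Suppose that for all $j$ and all unit vectors $v$,*

$$v^\top Jv\ge1/L,\qquad\|J\|_{\rm op}\le L,\qquad\|e_j^\top J_1v\|_{\psi_1}\le L .$$

*Let $\log p\le m\le p$, with $m$ and $K_0$ larger than constants depending on $L$. For fixed $\xi$ and $u_0$, with probability at least $1-p^{-4}$,*

$$\|J\hat u-\xi\|_\infty\le C\sqrt{\frac{\log p}m}\,(\|\xi\|_2+\|u_0\|_2),\qquad\|\hat u-u_0\|_2\le C\|\xi-Ju_0\|_2 .$$

The first bound concerns the population matrix and contains no $\ell_1$ norm of its inverse.

### 4.2 Estimation properties

**Assumption 2.**

(i) For $k\in\{A,B\}$, the eigenvalues of $\mathbb Ez_kz_k^\top$ lie in $[1/M,M]$, and $\|v^\top z_k\|_{\psi_2}\le M\|v\|_2$ for all $v$. Also $\mathbb Ey_B^2\le2$.

(ii) $\Gamma$ has at most $s$ nonzero entries, and at most $d$ in every row and column, where $1\le d\le s$.

The bound on $\mathbb Ey_B^2$ only fixes the scale of the response. Let $\mathcal P(d,s)$ be the class of pairs of distributions satisfying Assumption 2. From now on $K_0$ is sufficiently large in terms of $M$, and $K$ is sufficiently large in terms of $M$ and $K_0$. Define

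$$N=U^\top(\hat S_A-\hat S_B-\hat\Sigma_A\Gamma\hat H)V .$$

By (2.1), $N$ is centered given the first halves of the samples.

**Theorem 3.** *There is a constant $c_0\in(0,1]$ such that the following holds for all large $n$. Under Assumption 2 and $d\lambda+s\lambda^2\le c_0$, with probability at least $1-1/p$,*

$${\rm supp}(\tilde\Gamma)\subseteq{\rm supp}(\Gamma),\qquad\|\tilde\Gamma-\Gamma\|_\infty+\|\hat\Gamma-\Gamma\|_\infty\le C\lambda,$$

*and*

$$\|\hat\Gamma-\Gamma-N\|_\infty\le C(d\lambda^2+s\lambda^3). \tag{4.1}$$

In particular, $\tilde\Gamma$ recovers the support exactly if every nonzero entry exceeds $C\lambda$ in absolute value. No incoherence or irrepresentability condition is needed.

The remainder is small because of the product structure in (2.1). An error in the row or column of interest is multiplied by one residual of size $\lambda$. Every other error is multiplied by two such residuals.

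### 4.3 Size and power properties

**Assumption 3.** ${\rm Var}\big((a^\top x_B)(v^\top z_B)\big)\ge M^{-2}\|a\|_2^2\|v\|_2^2$ for all $a,v$.

For Gaussian data this follows from Assumption 2.

**Theorem 4.** *Let Assumptions 2 and 3 hold, and fix $\alpha\in(0,1)$.*

*(i) If $d\log p=o(\sqrt n)$ and $s\log^{3/2}p=o(n)$, then for every entry $\hat\sigma_{jl}=O_P(1)$ and*

$$\sqrt n(\hat\Gamma_{jl}-\Gamma_{jl})/\hat\sigma_{jl}\to\mathcal N(0,1)\quad\text{in distribution}.$$

*(ii) If $d\log^{3/2}p=o(\sqrt n)$, $s\log^4p=o(n)$ and $\log^7p=o(n)$, then for every nonempty $\mathcal G$,*

$$\mathbb P\Big(\sqrt n\max_{\mathcal G}|\hat\Gamma_{jl}-\Gamma_{jl}|\le c_\alpha\Big)\to1-\alpha .$$

*The test of $\Gamma_{\mathcal G}=0$ thus has asymptotic size $\alpha$. Its power tends to one if $\max_{\mathcal G}|\Gamma_{jl}|\ge C\lambda$.*

These limits hold along every sequence of distributions satisfying the assumptions, and hence uniformly. For testing $\beta_A=\beta_B$, the separation $\lambda$ is necessary even with equal, known covariances (Zhu and Bradic, 2016, Section 4.5). Here it is attained with dense slopes.

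### 4.4 Minimax optimality

**Theorem 5.** *Fix $M\ge4$ and $\gamma\in(0,1/2)$. Suppose that $2\le d\le s/2$, $s\le p^\gamma$ and $d\lambda+s\lambda^2\le c_0$. Let $\vartheta$ be either $\Delta_{12}$ or $\delta_1$. For all large $n$,*

$$\inf_{\hat\vartheta}\sup_{\mathcal P(d,s)}\mathbb E|\hat\vartheta-\vartheta|\ \asymp\ \frac1{\sqrt n}+\frac{d\log p}n+s\Big(\frac{\log p}n\Big)^{3/2}.$$

*Moreover, $\mathcal P(d,s)$ contains a Gaussian pair with $|\vartheta|\ge c(d\lambda^2+s\lambda^3)$ against which every level-$\alpha$ test of $\vartheta=0$ has power at most $\alpha+o(1)$. For $\vartheta=\delta_1$, this also holds for every level-$\alpha$ test of $\beta_A=\beta_B$.*

In this range, uniformly valid intervals of length $O(n^{-1/2})$ therefore exist if and only if

$$d=O(\sqrt n/\log p)\qquad\text{and}\qquad s=O(n/\log^{3/2}p).$$

The first two terms of the rate, and the restriction $s\le p^\gamma$, parallel the one-sample theory of Ren et al. (2015). The third term arises as follows. Two variables are each tied, with strength of order $\lambda$, to an unknown set of $s$ others. The conditional precisions of those $s$ variables then change by order $\lambda$. Neither the ties nor the changes are detectable, but together they mimic a change of order $s\lambda^3$ between the first two variables.

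## Conclusions and discussions

Sparsity of the difference is enough for root-$n$ two-sample inference, and it may be far weaker than the sparsity required in one sample. Behind this is a general fact: a well-conditioned matrix can be inverted out of sample, to the accuracy that debiasing needs, without being estimated.

Several questions remain. The tuning uses a bound on $M$, and the constants are not optimized; we report no numerical study. The minimax rate is not determined here when $d\lambda+s\lambda^2$ is large, or when $s$ is of order $\sqrt p$ or more. We also do not identify the smallest attainable variance when the inverse is not estimable.

## Appendix A. Concentration and Gaussian approximation

We use three facts from Vershynin (2018, Sections 2.7, 2.8 and 4.6).

- $\|XY\|_{\psi_1}\le\|X\|_{\psi_2}\|Y\|_{\psi_2}$.
- (Bernstein's inequality.) An average of $n$ i.i.d. variables with $\psi_1$ norm at most $b$ is within $Cb(\sqrt{x/n}+x/n)$ of its mean with probability at least $1-2e^{-x}$.
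- For vectors as in Assumption 2(i), the sample covariance of a fixed set of at most $n$ coordinates has operator norm at most $C$ with probability at least $1-2e^{-n}$.

**Proposition 1** (Chernozhukov, Chetverikov and Kato, 2017, Proposition 2.1, Corollary 4.2 and Lemma A.1). *Let $\phi_1,\dots,\phi_n$ be i.i.d. centered vectors in $\mathbb R^q$. Suppose their coordinates have bounded $\psi_1$ norms and variances bounded away from zero, and that $\log^7(qn)=o(n)$. Let $F$ be the distribution function of $\|Y\|_\infty$, where $Y\sim\mathcal N(0,\mathbb E\phi_1\phi_1^\top)$.*

*Then the law of $\|n^{-1/2}\sum_i\phi_i\|_\infty$ is within $o(1)$ of $F$ in Kolmogorov distance. The conditional law of $\|n^{-1/2}\sum_i\epsilon_i(\phi_i-\bar\phi)\|_\infty$ is within $o_P(1)$ of $F$. Moreover, $F(x+t)-F(x)\le Ct\sqrt{\log(2q)}$ for all $x$ and $t>0$.*

## Appendix B. Proofs

### B.1 Proof of Theorem 2

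Put $\rho=(1-L^{-4})^{1/2}$. For a unit vector $v$,

$$\|(I-\eta J)v\|_2^2\le1-2\eta/L+\eta^2L^2=\rho^2 .$$

Also $\rho^T\le1/m$. The block sizes sum to less than $m$. For large $m$, block $t$ has at least $m/(4(t+1)^2)$ elements and $T+1\le p$.

**Step 1: a good event.** The vector $a_t$ depends only on blocks $0,\dots,t-1$. Apply Bernstein's inequality conditionally on those blocks, with $x=7\log p$, and take a union bound over blocks and coordinates. With probability at least $1-p^{-4}$,

$$\|(\hat J_0-J)u_0\|_\infty\le\tau_0\|u_0\|_2,\qquad\|(\hat J_t-J)a_t\|_\infty\le\tau_t\|a_t\|_2\quad(1\le t\le T).$$

Work on this event.

**Step 2: contraction.** If $|\hat x-x|\le\tau$, then

$$|{\rm soft}_\tau(\hat x)|\le|x|,\qquad|{\rm soft}_\tau(\hat x)-x|\le2\tau .$$

Put $r_0=\xi-Ju_0$ and $r_t=(I-\eta J)a_t$ for $t\ge1$. Since $\eta\le1$, the first inequality gives $\|a_{t+1}\|_2\le\|r_t\|_2$ for every $t\ge0$. Hence $\|a_t\|_2\le\rho^{t-1}\|r_0\|_2$, and

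$$\|\hat u-u_0\|_2\le\eta\|r_0\|_2/(1-\rho).$$

**Step 3: telescoping.** Since $\eta Ja_t=a_t-r_t$,

$$J\hat u-\xi=\sum_{t=0}^T(a_{t+1}-r_t)-a_{T+1}.$$

The second inequality in Step 2 now yields

$$\|J\hat u-\xi\|_\infty\le2\tau_0\|u_0\|_2+\Big(2\sum_{t=1}^T\tau_t\rho^{t-1}+\frac1m\Big)\|r_0\|_2 .$$

The result follows from $\sum_t(t+1)^2\rho^{t-1}<\infty$ and $\|r_0\|_2\le\|\xi\|_2+L\|u_0\|_2$. ∎

### B.2 Proof of Theorem 1

With probability tending to one, $\tilde\theta$ lies in the ball of Assumption 1. Put $\tilde J=J(\tilde\theta)$ and apply Theorem 2 to $\tilde J^\top$, conditionally on the first block. For either starting vector, with probability tending to one,

$$\|\tilde J^\top\hat u-e_j\|_\infty\le C\sqrt{\log p/m},\qquad\frac1{2L}\le\|\hat u\|_2\le C .$$

The lower bound holds because the $j$th coordinate of $\tilde J^\top\hat u$ is at least $1/2$. Now decompose

$$
\begin{aligned}
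\hat\theta_j-\theta_{*,j}={}&-\frac1n\sum_i\hat u^\top\{g(\omega_i,\tilde\theta)-G(\tilde\theta)\}\\
&+(e_j-\tilde J^\top\hat u)^\top(\tilde\theta-\theta_*)+\hat u^\top\{\tilde J(\tilde\theta-\theta_*)-G(\tilde\theta)\}.
\end{aligned}
$$

The second term is $O_P(s\log p/m)$ by Hölder's inequality. The third is at most $L\|\hat u\|_2\|\tilde\theta-\theta_*\|_2^2/2$ in absolute value, which has the same order. Both are $o_P(n^{-1/2})$.

Given the first two blocks, the first term averages i.i.d. centered variables with bounded fourth moments and variance bounded away from zero. The Berry–Esseen theorem gives asymptotic normality. Chebyshev's inequality shows that $\hat\sigma^2$ is consistent for their conditional variance.

If $u_0$ is consistent for $u_*$, then $\|e_j-\tilde J^\top u_0\|_2=o_P(1)$. Theorem 2 then gives $\|\hat u-u_*\|_2=o_P(1)$. By Assumption 1(ii) and Minkowski's inequality, $u^\top g(\omega,\theta)$ is Lipschitz in $(u,\theta)$ as a map into $L^2$, for bounded $u$. The conditional variance therefore differs from ${\rm Var}(u_*^\top g(\omega,\theta_*))$ by $o_P(1)$. ∎

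### B.3 Proof of Theorem 3

Assumption 2 gives $\|\Delta\|_{\rm op}\le M$ and $\|\delta\|_2\le2M^2$. Thus $\|\Gamma\|_{\rm op}\le C$ and $\|\Delta\|_F\le M\sqrt s$.

**Step 1: the directions.** For $v=(w^\top,t)^\top$ we have $|w^\top\mu_B|\le(2w^\top\Sigma_Bw)^{1/2}$. Therefore

$$v^\top Hv=w^\top\Sigma_Bw+t\,w^\top\mu_B+t^2\ge\tfrac14(w^\top\Sigma_Bw+t^2)\ge\frac{\|v\|_2^2}{4M}.$$

Also $\|H\|_{\rm op}\le M+1$. So Theorem 2 applies to both $\Sigma_A$ and $H$ with $L=4M^2$. With probability at least $1-Cp^{-3}$,

$$\|\Sigma_AU-I\|_\infty+\|HV-I\|_\infty\le C\lambda,\qquad\max_j\|u_j\|_2+\max_l\|v_l\|_2\le C. \tag{B.1}$$

Condition on first halves for which (B.1) holds. Put

$$R_A=\hat\Sigma_AU-I,\qquad R_B=\hat HV-I,\qquad P_A=\hat\Sigma_A-\Sigma_A,\qquad P_B=\hat S_B-S_B .$$

Below we apply Bernstein's inequality $O(p^2)$ times with $x=4\log p$. The total failure probability is $O(p^{-2})$. The first application gives $\|R_A\|_\infty+\|R_B\|_\infty\le C\lambda$.

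**Step 2: the noise.** Define $f_{i,jl}$ as in (2.2), with $\hat b_l$ and $\hat w_j$ replaced by

$$b_l=\Gamma Hv_l,\qquad w_j=\Delta\Sigma_Au_j .$$

These vectors have bounded norms. Hence the variables $\phi_{i,jl}=f_{i,jl}-\mathbb Ef_{i,jl}$ have bounded $\psi_1$ norms and are i.i.d. over $i$. Expanding $N$ with (2.1) and $\Gamma(\hat H-H)=\Delta P_B$ gives

$$N_{jl}=\frac1n\sum_i\phi_{i,jl}-Q_{jl},\qquad Q_{jl}=u_j^\top P_A\Delta P_Bv_l. \tag{B.2}$$

Each coordinate of $\Delta P_Bv_l$ is a centered average. Its summands have $\psi_1$ norm at most $C$ times the Euclidean norm of the corresponding row of $\Delta$. The same holds for $\Delta P_Au_j$. Summing squares over coordinates gives

$$\max_{j,l}\big(\|\Delta P_Au_j\|_2^2+\|\Delta P_Bv_l\|_2^2\big)\le Cs\lambda^2,\qquad\mathbb E\big(\|\Delta P_Au_j\|_2^2+\|\Delta P_Bv_l\|_2^2\big)\le\frac{Cs}n. \tag{B.3}$$

Given sample $B$, $Q_{jl}$ is a centered average whose summands have $\psi_1$ norm at most $C\|\Delta P_Bv_l\|_2$. Thus

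$$\|Q\|_\infty\le C\sqrt s\,\lambda^2,\qquad\mathbb EQ_{jl}^2\le Cs/n^2. \tag{B.4}$$

Since $s\lambda^2\le1$, we obtain $\|N\|_\infty\le C\lambda$ and $\mathbb EN_{jl}^2\le C/n$. Take $K$ large enough that

$$\|\Gamma\|_\infty\le K,\qquad\max(\|N\|_\infty,\|R_A\|_\infty,\|R_B\|_\infty)\le K\lambda .$$

**Step 3: the iteration.** For any $D$, with $E=D-\Gamma$,

$$Z(D)-\Gamma-N=E-(I+R_A)^\top E(I+R_B)=-R_A^\top E-ER_B-R_A^\top ER_B .$$

If ${\rm supp}(E)\subseteq{\rm supp}(\Gamma)$, the entries of the three terms are sums of at most $d$, $d$ and $s$ nonzero products. Hence

$$\|Z(D)-\Gamma-N\|_\infty\le(2Kd\lambda+K^2s\lambda^2)\|E\|_\infty\le\|E\|_\infty/8, \tag{B.5}$$

provided $c_0$ is small. This bound is deterministic, so $D$ may depend on the data.

We claim that $\|Z(D_t)-\Gamma\|_\infty\le h_t$ for every $t$. For $t=0$, (B.5) gives the bound $K\lambda+K/8\le h_0$. Suppose the claim holds at $t$. Then $D_{t+1}$ vanishes off ${\rm supp}(\Gamma)$, and $\|D_{t+1}-\Gamma\|_\infty\le2h_t$. By (B.5),

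$$\|Z(D_{t+1})-\Gamma\|_\infty\le K\lambda+h_t/4\le h_{t+1}.$$

This proves the claim. The last threshold is at most $3K\lambda$, so $\|\tilde\Gamma-\Gamma\|_\infty\le6K\lambda$. Applying (B.5) to $\tilde\Gamma$ gives (4.1) and the bound on $\|\hat\Gamma-\Gamma\|_\infty$. ∎

### B.4 Proof of Theorem 4

In both parts $d\lambda+s\lambda^2\to0$. We keep the conditioning and notation of Section B.3.

**Step 1: nondegeneracy.** We have $u_j+w_j=\Omega_B\Sigma_Au_j$. By (B.1), both this vector and $v_l$ have norms bounded away from zero. The two products in $f_{i,jl}$ are independent, so Assumption 3 gives $c\le{\rm Var}(\phi_{1,jl})\le C$.

**Step 2: the estimated summands.** Put $E=\tilde\Gamma-\Gamma$, and let $E_x$ consist of its first $p$ columns. Then

$$\hat b_l-b_l=E(e_l+R_Be_l)+\Delta P_Bv_l,\qquad\hat w_j-w_j=E_x^\top(e_j+R_Ae_j)+\Delta P_Au_j .$$

By Theorem 3,

$$\|Ee_l\|_2^2\le Cd\lambda^2,\qquad\|ER_Be_l\|_2^2\le Cds\lambda^4\le Cd\lambda^2 .$$

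The same bounds hold for the terms with $E_x^\top$.

Because $\Delta$ is symmetric, both differences are supported on the indices of the nonzero rows of $\Gamma$. This is a fixed set of size at most $s\le n$. On it, $\hat\Sigma_A$ and $\hat\Sigma_B$ have bounded operator norms with probability tending to one. Set

$$\nu_{jl}=\max_i\max\{|u_j^\top x_{A,i}|,\ |v_l^\top z_{B,i}|\}.$$

Centering does not increase a sum of squares, so

$$
\begin{aligned}
\chi_{jl}^2&:=\frac1n\sum_i(\hat\phi_{i,jl}-\phi_{i,jl}+\bar\phi_{jl})^2\le\frac1n\sum_i(\hat f_{i,jl}-f_{i,jl})^2\\
&\le C\nu_{jl}^2\big(d\lambda^2+\|\Delta P_Au_j\|_2^2+\|\Delta P_Bv_l\|_2^2\big).
\end{aligned}
\tag{B.6}
$$

**Step 3: proof of (i).** By (4.1), (B.2) and the second bound in (B.4),

$$\sqrt n(\hat\Gamma_{jl}-\Gamma_{jl})=n^{-1/2}\sum_i\phi_{i,jl}+o_P(1).$$

For a single entry, $\nu_{jl}^2=O_P(\log n)$. Then (B.3) and (B.6) give

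$$\chi_{jl}^2=O_P\big((d\lambda^2+s/n)\log n\big)=o_P(1),$$

where we used $n\le p$. So $\hat\sigma_{jl}^2$ is consistent for ${\rm Var}(\phi_{1,jl})$. The Berry–Esseen theorem finishes the proof of (i).

**Step 4: proof of (ii).** Uniformly over entries, the error in the linear approximation of Step 3 is

$$O_P\big(\sqrt n(d\lambda^2+s\lambda^3+\sqrt s\,\lambda^2)\big)=o_P(\log^{-1/2}p).$$

Also $\max\nu_{jl}^2=O_P(\log p)$, so $\max\chi_{jl}^2=O_P(s\lambda^2\log p)=o_P(\log^{-2}p)$. Given the data, replacing $\hat\phi_i$ by $\phi_i-\bar\phi$ changes the multiplier maximum by at most

$$C\sqrt{\log p}\,\max\chi_{jl}=o_P(\log^{-1/2}p)$$

in conditional expectation.

Apply Proposition 1 to the coordinates in $\mathcal G$. Its anti-concentration bound absorbs both errors. The law of $\sqrt n\max_{\mathcal G}|\hat\Gamma_{jl}-\Gamma_{jl}|$ and the conditional multiplier law thus approach the same continuous distribution function $F$. This proves the coverage statement.

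Fixed quantiles of $F$ are $O(\sqrt{\log p})$. Hence $c_\alpha\le C\sqrt{\log p}$ with probability tending to one. The power statement now follows from $\|\hat\Gamma-\Gamma\|_\infty\le C\lambda$. ∎

### B.5 Proof of Theorem 5

For the upper bound, truncate the relevant entry of $\hat\Gamma$ to $[-K,K]$. Use (4.1) and the conditional bound $\mathbb EN_{jl}^2\le C/n$. The exceptional event contributes at most $2K/p\le2K/n$.

For the lower bound, single out a pair $\zeta=(\zeta_1,\zeta_2)$ of variables, and put $\omega=(x_3,\dots,x_p)$.

- If $\vartheta=\Delta_{12}$, let $\zeta=(x_1,x_2)$ and let $y$ be an independent standard normal variable.
- If $\vartheta=\delta_1$, let $\zeta=(x_1,y)$ and let $x_2$ be an independent standard normal variable.

All distributions below are centered Gaussian.

**Step 1: a family of nulls.** Set $\ell=c_1\lambda$ with $c_1=\sqrt{1-2\gamma}/8$. Choose parameters in one of two ways:

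| | $q$ | $\kappa_A$ | $\kappa_B$ | $\varepsilon_A$ | $\varepsilon_B$ |
|---|---|---|---|---|---|
| Case I | $s$ | $(\ell,\ell)^\top$ | $(\ell,\ell)^\top$ | $0$ | $\ell$ |
| Case II | $d$ | $(0,\ell)^\top$ | $(\ell,\ell)^\top$ | $0$ | $0$ |

For a set $T$ of $q$ coordinates of $\omega$, with indicator vector $\mathbf 1_T$, give $(\zeta,\omega)$ in population $k$ the precision matrix

$$\Theta_k(T)=\begin{pmatrix}I_2+q\kappa_A\kappa_A^\top&-\kappa_k\mathbf 1_T^\top\\-\mathbf 1_T\kappa_k^\top&I+\varepsilon_k\,{\rm diag}(\mathbf 1_T)\end{pmatrix}.$$

Since $q\ell^2\le1/64$,

$$\|\Theta_k(T)-I\|_{\rm op}\le2q\ell^2+\ell\sqrt{2q}+\ell\le1/2 .$$

So Assumption 2(i) holds for $M\ge4$.

The difference $\Theta_B(T)-\Theta_A(T)$ has $s$ nonzero diagonal entries in Case I. In Case II it has $2d$ nonzero entries, joining $\zeta_1$ to $T$. In both cases its row for $\zeta_2$ vanishes.

When $\zeta_2=x_2$, this gives $\Delta_{12}=0$ and $\delta=0$. When $\zeta_2=y$, the conditional law of $y$ given $x$ is the same in both populations. Then $\delta=0$, and $\Delta$ is the $x$-block of the difference of the joint precision matrices. Thus every such pair belongs to $\mathcal P(d,s)$ and has $\vartheta=0$ and $\beta_A=\beta_B$.

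Let $\mathbb P_0$ be the mixture of the laws of the data over a uniformly chosen $T$.

**Step 2: an alternative.** By the Schur complement formula, the marginal precision matrices of $\zeta$ are

$$\Lambda_A=I_2,\qquad\Lambda_B=I_2+q\kappa_A\kappa_A^\top-\frac{q\kappa_B\kappa_B^\top}{1+\varepsilon_B}.$$

They do not depend on $T$. Under $\mathbb P_1$, let $\zeta$ have these same marginal laws, and let $\omega$ be an independent standard normal vector.

For this pair, $\Gamma$ has at most four nonzero entries and at most two in each row or column. Also $\|\Lambda_B-I_2\|_{\rm op}\le2q\ell^2\le1/32$. So the pair belongs to $\mathcal P(d,s)$.

Its value of $\vartheta$ is $(\Lambda_B)_{12}$ for the network and $(\Lambda_B)_{12}/(\Lambda_B)_{22}$ for the regression. Finally,

$$(\Lambda_B)_{12}=\frac{s\ell^3}{1+\ell}\ \text{ in Case I},\qquad(\Lambda_B)_{12}=-d\ell^2\ \text{ in Case II}.$$

**Step 3: indistinguishability.** Condition on all $4n$ observations of $\zeta$, which have the same law under $\mathbb P_0$ and $\mathbb P_1$. By Chebyshev's inequality, $\sum_i\|\zeta_i\|_2^2\le20n$ with probability tending to one, where the sum runs over these observations. Work on this event.

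Given $T$, the coordinates of $\omega$ are conditionally independent. Those outside $T$ are standard normal. Those in $T$ have law

$$\mathcal N\Big(\frac{\kappa_k^\top\zeta}{1+\varepsilon_k},\ \frac1{1+\varepsilon_k}\Big).$$

For $0\le v\le1/2$, the likelihood ratio of $\mathcal N(a,1-v)$ to $\mathcal N(0,1)$ has second moment

$$(1-v^2)^{-1/2}\exp\{a^2/(1+v)\}\le\exp(v^2+a^2)$$

under $\mathcal N(0,1)$. Here $a^2\le2\ell^2\|\zeta\|_2^2$, with $v=0$ in sample $A$ and $v\le\ell$ in sample $B$. The likelihood ratio for all observations of one coordinate in $T$ therefore has second moment $W$ satisfying

$$1\le W\le\exp(42n\ell^2)=p^{42c_1^2}.$$

Let $T'$ be an independent copy of $T$. The conditional $\chi^2$ divergence of $\mathbb P_0$ from $\mathbb P_1$ satisfies

$$1+\chi^2=\mathbb E\,W^{|T\cap T'|}\le\Big(1+\frac{q(W-1)}{p-2}\Big)^q\le\exp\Big(\frac{q^2W}{p-2}\Big).$$

The first inequality holds because sampling without replacement is dominated in convex order by sampling with replacement (Hoeffding, 1963, Theorem 4). Since $q\le p^\gamma$ and $42c_1^2<1-2\gamma$, the right side tends to one. Hence ${\rm TV}(\mathbb P_0,\mathbb P_1)\to0$.

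**Step 4: conclusion.** A level-$\alpha$ test has rejection probability at most $\alpha$ under $\mathbb P_0$, and hence at most $\alpha+o(1)$ under $\mathbb P_1$. Choosing the case with the larger $|\vartheta|$ proves the testing assertions. Le Cam's two-point bound gives risk at least $c(d\lambda^2+s\lambda^3)$.

For the remaining term, compare two pairs in which $\omega$ is standard normal and independent of $\zeta$, and $\Lambda_A=I_2$. In one pair, $\Lambda_B=I_2$. In the other, $\Lambda_B$ has unit diagonal and off-diagonal entry $c/\sqrt n$. The Kullback–Leibler divergence between the laws of the data is $O(c^2)$, while $\vartheta$ differs by $c/\sqrt n$. Pinsker's inequality and the two-point bound give risk of order at least $n^{-1/2}$. ∎
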